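\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[A one-pass theorem at infinity]{A one-pass theorem at infinity \\ for focusing wave and Klein-Gordon equations}
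\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 35B44, 35B45}
\keywords{nonlinear wave equation, one-pass theorem, a priori bound, type II blow-up, blow-up rate}

\begin{abstract}
For the focusing Klein-Gordon equation up to the energy-critical power, and for the energy-critical wave equation, we prove that a solution which goes far enough from a ball of the energy space never returns to it. No symmetry or energy restriction is imposed. Hence every global solution is bounded, and every blow-up is of type I or of type II. We also extend the Merle-Zaag blow-up rate at the maximal time of existence to all energy-subcritical powers.
\end{abstract}

\maketitle

\section{Introduction}

We study real-valued solutions of the focusing equation
\EQ{\label{eq}
 \Box u+mu=|u|^{p-1}u,\qquad (t,x)\in\R^{1+d},\quad \Box=\p_t^2-\Delta,}
where $d\ge2$, $m\in\{0,1\}$ and $1<p<\I$. The conformal and the energy-critical powers are
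\[
 p_c=1+\frac4{d-1},\qquad p_S=1+\frac4{d-2}\quad(p_S=\I\text{ if }d=2).
\]
The conserved energy
\[
 E(\vec u)=\int_{\R^d}\Bigl[\frac12(u_t^2+|\na u|^2+mu^2)-\frac{|u|^{p+1}}{p+1}\Bigr]dx,\qquad \vec u:=(u,u_t),
\]
is defined on the space $\HH$ in each of the following two cases:
\begin{enumerate}
\item[(KG)] $m=1$, $p\le p_S$ and $\HH=H^1\times L^2$;
\item[(W)] $m=0$, $d\ge3$, $p=p_S$ and $\HH=\dot H^1\times L^2$.
\end{enumerate}
The energy does not control the norm of $\HH$, and solutions can blow up in finite time, see Levine~\cite{Lev}. Before describing the solutions which do not, one has to know whether they are bounded.

For (KG) this question goes back to Cazenave~\cite{Caz}. He proved that global solutions are bounded if $p\le d/(d-2)$ and $d\ge3$, or if $p\le5$ and $d=2$. Ohta and Todorova~\cite{OT} covered $p<p_c$, using an argument of Merle and Zaag. For radial solutions of the damped equation, Burq, Raugel and Schlag~\cite{BRS} reached all $p<p_S$. To our knowledge the undamped problem has been open for $p_c<p\le p_S$, for example for $3<p\le 5$ in $\R^3$.

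For (W), Duyckaerts, Kenig and Merle~\cite{DKM1} showed that a global solution is bounded along some sequence of times. In the radial case with $d=3$ they obtained the bound for all times as a part of the soliton resolution; see \cite{DKM2} for higher odd dimensions. Their result also shows that a radial blow-up is either of {\em type I}, meaning that the norm tends to infinity, or of {\em type II}, meaning that it stays bounded. Both types occur \cite{Lev,KST}. Without symmetry, neither unbounded global solutions nor blow-up of mixed type seem to have been excluded, and boundedness is a hypothesis in the work of Duyckaerts, Jia, Kenig and Merle~\cite{DJKM}.

In all these problems, the scenario to be ruled out is an orbit which makes larger and larger excursions from a fixed ball. Nakanishi and Schlag~\cite{NS} ruled out a similar scenario near the ground state of the cubic Klein-Gordon equation, for energies slightly above that of the ground state. Their {\em one-pass theorem} says that a solution ejected from a neighborhood of the ground states cannot come back. They integrate a localized virial identity from the time of departure to the time of return, with a cut-off along light cones, so that the boundary terms and the errors are controlled by the two end states. The excursion then contributes more to the identity than the end states allow. We adapt their no-return statement, with a large ball in place of the neighborhood of the ground states.

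\begin{thm}[One-pass theorem]\label{thm:onepass}
Assume {\rm(KG)} or {\rm(W)}. For every $R>0$ there is $R_*=R_*(R,d,p)$ with the following property. If $u$ is a solution on an interval $I$, and
\[
 \|\vec u(t_1)\|_\HH\le R,\qquad \|\vec u(t_0)\|_\HH>R_*
\]
for some $t_1<t_0$ in $I$, then $\|\vec u(t)\|_\HH>R$ for all $t\in I\cap(t_0,\I)$.
\end{thm}

This answers the above questions.

\begin{thm}\label{thm:global}
Assume {\rm(KG)} or {\rm(W)}, and let $u$ be a solution on its maximal forward interval $[0,T_+)$.
\begin{enumerate}
\item If $T_+=\I$, then $\sup_{t\ge0}\|\vec u(t)\|_\HH$ is finite, with a bound depending only on $\|\vec u(0)\|_\HH$, $d$ and $p$.
\item If $T_+<\I$, then $\|\vec u(t)\|_\HH$ either tends to infinity as $t\to T_+$ or stays bounded. In the first case, all solutions with data close enough to $\vec u(0)$ blow up in finite time.
\end{enumerate}
\end{thm}

For (W) with $d\in\{3,4,5\}$, it is proved in \cite{DJKM} that every bounded solution decomposes, along a sequence of times and up to an error vanishing in $\HH$, into finitely many modulated traveling waves and a free wave (a regular part, if $T_+<\I$). By Theorem~\ref{thm:global}, this holds for every solution except for type I blow-up.

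The power $p_c$ has also been the limit of the theory of blow-up rates. Let $p<p_S$ and $m\in\{0,1\}$, and take data in the uniformly local space $H^1_{\rm loc,u}\times L^2_{\rm loc,u}$, whose norm is the supremum of the $H^1\times L^2$ norms on unit balls. Suppose that the maximal time of existence $T_+$ in this space is finite. By finite speed of propagation, $u$ extends to a maximal domain $\{0\le t<T(x)\}$, where $T$ is $1$-Lipschitz. Put
\[
 a:=\frac2{p-1},\qquad \si:=2a+2-d>0,
\]
and for $z_0=(t_0,x_0)$ and $\tau>0$ define the scale invariant quantity
\[
 W(z_0,\tau):=\tau^{\si}\int_{|x-x_0|<\tau}\bigl[u_t^2+|\na u|^2+\tau^{-2}u^2\bigr](t_0-\tau,x)\,dx.
\]
An upper bound on $W$ says that $u$ is no larger than the solution $c(t_0-t)^{-a}$ of the ODE $\ddot u=u^p$. Following Antonini and Merle~\cite{AM}, Merle and Zaag proved such a bound for $m=0$ and $p\le p_c$. They did so first for $t_0=T_+$, uniformly in $x_0$ \cite{MZ1,MZ2}. Then they treated $t_0=T(x_0)$ at the {\em non-characteristic} points \cite{MZ3}, namely those near which
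\EQ{\label{nonchar}
 T(x)\ge T(x_0)-\de|x-x_0|}
for some $\de<1$. For $p_c<p<p_S$, which is the range $0<\si<1$, Killip, Stovall and Visan~\cite{KSV} and Hamza and Zaag~\cite{HZ} obtained time averaged bounds. For the gradient these lose essentially a factor $\tau^{\si-1}$ in $W$. We remove both the loss and the time average.

\begin{thm}\label{thm:rate}
Let $1<p<p_S$ and let $u$ be as above.
\begin{enumerate}
\item There is $C=C(d,p)$ such that for all sufficiently small $\tau>0$,
\[
 C^{-1}\le\sup_{x_0\in\R^d}W((T_+,x_0),\tau)\le C.
\]
\item Suppose that \eqref{nonchar} holds near $x_0$ with $\de<\de_p:=\sqrt{1-4/(p+1)^2}$, or that $T$ is differentiable at $x_0$ with $|\na T(x_0)|<1$. Then $W((T(x_0),x_0),\tau)$ is bounded as $\tau\to0$. In particular, this is true at almost every non-characteristic point.
\end{enumerate}
\end{thm}

Part (1) extends the blow-up rate of \cite{MZ1,MZ2} to the whole subcritical range. Part (2) extends \cite{MZ3} only partially: we do not treat the non-characteristic points which satisfy neither of its conditions.

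The virial identity used in \cite{NS} owes its sign to the variational structure near the ground state energy, which is not available here. We use the null component of the energy-momentum vector, cut off along a null hyperplane $t=x\cdot\om+c$. The flux through that hyperplane is $(u_t+\om\cdot\na u)^2$, whatever the nonlinearity. This is the null energy condition for scalar fields, familiar from general relativity \cite{HE}. So the flux through every null hyperplane is bounded by the two end states. For $p<p_S$, this is enough to exclude concentration. For $p=p_S$, it bounds the size of each bubble but not their number, since a hyperplane need not meet many of them. To count them, we show that the localized flux is essentially a Lipschitz function of the hyperplane, so that a bubble is detected even by hyperplanes which miss it. Theorem~\ref{thm:rate} needs one more ingredient, an energy estimate in cones wider than the light cone.

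\section{Null hyperplanes}\label{sec:null}

We write $z=(t,x)$ and $\p u=(u_t,\na u)$. The balls in $\R^d$ and in $\R^{1+d}$ are denoted by $B(x,r)$ and $\BB(z,r)$, respectively. Repeated Greek indices are summed from $0$ to $d$, with $\p_0=\p_t$. Implicit constants depend only on $d$ and $p$, unless otherwise stated.

We use the following standard facts on the Cauchy problem, see \cite{GV,SS,KSV} for $p<p_S$ and \cite{KM,BCLPZ,IMN} for $p=p_S$. Solutions are the strong solutions given by this theory, with finite Strichartz norms on compact time intervals.
\begin{enumerate}
\item[(A)] The problem is locally wellposed in $\HH$. If $p<p_S$, then a time of existence, and a bound for the solution up to that time, are determined by the $H^1\times L^2$ norm of the data. In the case (W), small data give global solutions which stay small.
\item[(B)] If $p<p_S$, then for data which are small in $H^1\times L^2$ the solution exists for $|t|\le2$, and its norm is bounded by a constant multiple of the initial norm. This is uniform in $m\in[0,1]$.
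\item[(C)] Two solutions whose data agree on a ball agree in its domain of determination.
\end{enumerate}
By a solution in an open subset of $\R^{1+d}$ we mean a function which agrees with a finite energy solution near each point.

Let $G(u):=mu^2/2-|u|^{p+1}/(p+1)$. The symmetric energy-momentum tensor is
\begin{align*}
 &\Theta^{00}=\tfrac12|\p u|^2+G(u),\qquad \Theta^{0j}=-u_t\p_ju,\\
 &\Theta^{jk}=\p_ju\,\p_ku+\de_{jk}\bigl[\tfrac12(u_t^2-|\na u|^2)-G(u)\bigr],
\end{align*}
and solutions satisfy the conservation laws
\EQ{\label{cons}
 \p_\al\Theta^{\al\be}=0}
in the sense of distributions. For $d\le6$ this follows by mollifying the equation, since $u$ is locally in $L^p_tL^{2p}_x$; in general it follows by the usual approximation with regular solutions. We measure the size of a solution by
\[
 N(t):=\int_{\R^d}\bigl[|\p u|^2+mu^2+|u|^{p+1}\bigr](t,x)\,dx\gec\|\Theta(t)\|_{L^1}.
\]
By the Sobolev inequality, Theorem~\ref{thm:onepass} is equivalent to the implication
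\EQ{\label{goal}
 N(t_1),N(t_2)\le K,\quad t_1\le t_0\le t_2\ \implies\ \|\vec u(t_0)\|_\HH\le C(K)}
for all $K\ge1$ and all solutions on $[t_1,t_2]$.

For $\om\in S^{d-1}$, let
\[
 \ell_\om(z):=t-x\cdot\om,\qquad n:=\p\ell_\om=(1,-\om),\qquad L_\om:=\p_t+\om\cdot\na.
\]
The function $G$ cancels when $\Theta$ is contracted twice with $n$:
\EQ{\label{nec}
 \Theta^{\al\be}n_\al n_\be=(L_\om u)^2.}
Hence for any bounded smooth function $h$ on $\R$ with bounded derivative, \eqref{cons} gives
\EQ{\label{virial}
 \Bigl[\int_{\R^d}h(\ell_\om)\Theta^{0\be}n_\be\,dx\Bigr]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_{\R^d}h'(\ell_\om)(L_\om u)^2\,dxdt.}
This is our monotonicity formula. The left-hand side is $O(K\|h\|_\I)$ under the hypothesis of \eqref{goal}.

To obtain local information from it, note that $\BB(z,r)$ lies in the slab $|\ell_\om-\ell_\om(z)|\le2r$. We will use a nondecreasing $h$ such that
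\EQ{\label{h}
 \|h\|_\I\lec1,\qquad h'(s)\ge1/r\quad\text{for }|s-\ell_\om(z)|\le2r,}
and then sum over $\om=\pm e_1,\dots,\pm e_d$, for which
\EQ{\label{span}
 \sum_\om(L_\om u)^2=2d\,u_t^2+2|\na u|^2.}

We also need the identity behind the convexity argument of \cite{Lev,Caz}. The equation implies $\Box(u^2/2)=u_t^2-|\na u|^2-mu^2+|u|^{p+1}$. Hence, for $\frac1{p+1}<\theta<\frac12$,
\EQ{\label{q}
 q&:=\Theta^{00}+\tfrac\theta2\Box(u^2)\\
 &=(\tfrac12+\theta)u_t^2+(\tfrac12-\theta)(|\na u|^2+mu^2)+(\theta-\tfrac1{p+1})|u|^{p+1}}
has positive coefficients. If $m=1$, then $y(t):=\|u(t)\|_2^2$ satisfies
\EQ{\label{y}
 E+\tfrac\theta2y''(t)=\int_{\R^d}q\,dx\simeq N(t)\ge y(t).}
At an interior maximum of $y$ we therefore have $y\lec E$. Thus the hypothesis of \eqref{goal} implies
\EQ{\label{L2}
 m\|u(t)\|_2^2\lec K\qquad(t_1\le t\le t_2).}

\section{One-pass theorem: subcritical powers}\label{sec:sub}

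A space-time bound for the energy density trivially bounds its time average over an interval of length $\la$ by $O(\la^{-1})$. This is small after rescaling only if $\si>1$, that is, if $p<p_c$. The null flux improves the bound to $O(1)$ on balls of radius $\la$, which leads to the following lemma.

\begin{lem}\label{lem:local}
Let $p<p_S$, $0\le m\le1$ and $0<\rho\le1$. Let $u$ be a solution in $\BB(z_0,2\rho)$, $z_0=(t_0,x_0)$, such that
\[
 A:=\int_{\BB(z_0,2\rho)}\bigl[|\p u|^2+u^2+|u|^{p+1}\bigr]dz\le A_0.
\]
Then
\[
 \int_{B(x_0,\rho/2)}\bigl[|\p u|^2+u^2\bigr](t_0,x)\,dx\le C(A_0,\rho)A.
\]
\end{lem}
\begin{proof}
The function $\la^au(z+\la\,\cdot)$ solves \eqref{eq} with mass $m\la^2$. So we may assume that $\rho=1$ and $z_0=0$. Let $\chi\in C_0^\I(\BB(0,2))$ be nonnegative and equal to $1$ on $\BB(0,1)$. Testing \eqref{cons} with $\chi h(\ell_\om)n_\be$, we get
\[
 \int\chi h'(\ell_\om)(L_\om u)^2\,dz=-\int h(\ell_\om)\Theta^{\al\be}n_\be\,\p_\al\chi\,dz\lec A\|h\|_\I.
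\]
Fix $z=(0,x)$ with $|x|<1/2$. By \eqref{h} and \eqref{span},
\[
 \int_{\BB(z,r)}|\p u|^2\lec Ar\qquad(0<r\le1/2).
\]
By Poincar\'e's inequality, the means of $u$ on $\BB(z,r)$ and on $\BB(z,r/2)$ differ by $O(A^{1/2}r^{1-d/2})$. The mean on $\BB(z,1/2)$ is $O(A^{1/2})$. Summing over dyadic radii and using Poincar\'e's inequality once more, we see that the mean of $u^2$ on $\BB(z,r)$ is $O(Ar^{2-d}\log^2r)$. Hence, for $\la\le1/8$, the solution $v:=\la^au(z+\la\,\cdot)$ satisfies
\[
 \int_{\BB(0,4)}\bigl[|\p v|^2+v^2\bigr]\lec A\la^\si\log^2\la.
\]
So there is a time $s\in(-1,0)$ at which the square of the $H^1\times L^2$ norm of $\vec v(s)$ on $B(0,3)$ obeys the same bound. Multiply $\vec v(s)$ by a cut-off function which is supported in $B(0,3)$ and equal to $1$ on $B(0,2)$. Since $\si>0$, we can choose $\la=\la(A_0)$ so small that (B) applies to these data. By (C), the resulting solution agrees with $v$ on $B(0,1)$ at time $0$. Scaling back,
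\[
 \int_{B(x,\la)}\bigl[|\p u|^2+u^2\bigr](0,x')\,dx'\le C(A_0)A.
\]
It remains to cover $B(0,1/2)$ by $O(\la^{-d})$ such balls.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onepass} for $p<p_S$]
We prove \eqref{goal}. By (A), there is $\tau=\tau(K)\in(0,1]$ such that the conclusion holds if $t_0$ is within distance $\tau$ of $t_1$ or $t_2$. Otherwise, test \eqref{y} with a nonnegative cut-off which is supported in $|t-t_0|<\tau$ and equal to $1$ for $|t-t_0|\le\tau/2$. In view of \eqref{L2}, this gives
\[
 \int_{|t-t_0|<\tau/2}N(t)\,dt\lec K/\tau.
\]
Now cover $\R^d$ by balls $B(x_0,\tau/8)$ centered on a lattice, apply Lemma~\ref{lem:local} with $\rho=\tau/4$ to each of them, and sum.
\end{proof}

\section{One-pass theorem: the critical power}\label{sec:crit}

In this section $d\ge3$, $m\in\{0,1\}$ and $p+1=2^*:=2d/(d-2)$. We assume the hypothesis of \eqref{goal} and translate time so that $t_0=0$.

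\subsection{Morrey bounds}
Extend $u$ to $t<t_1$ and to $t>t_2$ as a solution of $\Box u=0$ with the data $\vec u(t_1)$ and $\vec u(t_2)$, respectively. In these two regions define $\Theta$ with $G=0$. Then \eqref{nec} holds on $\R^{1+d}$, and \eqref{cons} becomes
\EQ{\label{mu}
 \p_\al\Theta^{\al0}=\mu:=G(u)(\de_{t=t_1}-\de_{t=t_2}),\qquad \p_\al\Theta^{\al j}=0,}
where the measure $\mu$ has total variation $O(K)$. The free energy is conserved in both regions. So \eqref{virial}, applied on each of the three time intervals, yields
\EQ{\label{flux}
 \int_{\R^{1+d}}h'(\ell_\om)(L_\om u)^2\,dz\lec K\|h\|_\I\qquad(h'\ge0).}

\begin{lem}\label{lem:morrey}
There is $K_1=K_1(K)$ such that for all $z$, $x$ and $r>0$,
\EQ{\label{morrey}
 \int_{\BB(z,r)}\bigl[|\Theta|+|u|^{2^*}\bigr]\le K_1r,\qquad \int_{B(x,r)}|u(0)|\le K_1r^{1+d/2}.}
\end{lem}
\begin{proof}
Let $f:=|\p u|$. From \eqref{flux}, \eqref{h} and \eqref{span} we get
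\EQ{\label{morrey0}
 \int_{\BB(z,r)}f^2\lec Kr.}
The bound for $|u|^{2^*}$ is then a case of Adams' inequality~\cite{Ad}; we recall the proof by Hedberg's method \cite{Hed,CF}. Let $\MM$ denote the Hardy-Littlewood maximal operator. The means of $u$ on $\BB(z,r)$ tend to $0$ as $r\to\I$, because $u\in L^\I_tL^{2^*}_x$. The means for the radii $r$ and $2r$ differ by at most
\[
 C\min\bigl(r\MM f(z),K^{1/2}r^{1-d/2}\bigr).
\]
Summing over dyadic $r$, we obtain $|u|^{2^*}\lec K^{2/(d-2)}(\MM f)^2$ almost everywhere.

Next, $\MM f$ satisfies \eqref{morrey0} as well. Indeed, the part of $f$ in $\BB(z,2r)$ is handled by the maximal theorem, and the maximal function of the rest is $O(K^{1/2}r^{-d/2})$ on $\BB(z,r)$. This proves the bound for $|u|^{2^*}$. The bound for $\Theta$ follows, using \eqref{L2} for the mass term.

For the last estimate, integrate $|u(0,x)|\le\int_0^r(r^{-1}|u|+|u_t|)(t,x)\,dt$ over the ball, and apply H\"older's inequality with the bounds just obtained.
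\end{proof}

\subsection{Dependence of the flux on the hyperplane}
For a function $\chi$ on $\R^{1+d}$, define the localized flux through $\{\ell_\om=c\}$ by
\[
 F_\chi(\om,c):=\int_{\R^d}\bigl[\chi(L_\om u)^2\bigr](c+x\cdot\om,x)\,dx.
\]
For each $\om$ it is defined for almost every $c$, and \eqref{flux} means that
\EQ{\label{F1}
 F_1(\om,c)\lec K.}
Let $\chi\in C_0^\I(\R^{1+d})$ and $\Psi\in C^\I(\R^{1+d})$. Test \eqref{mu} with $\chi\p_\be\Psi-\Psi\p_\be\chi$. The terms with two first order derivatives cancel, since $\Theta$ is symmetric, so that
\[
 \int\chi\,\Theta^{\al\be}\p_\al\p_\be\Psi\,dz=\int\Psi\,\Theta^{\al\be}\p_\al\p_\be\chi\,dz-\int(\chi\Psi_t-\Psi\chi_t)\,d\mu.
\]
Choose $\Psi=\int(\ell_\om-c)_+g(c)\,dc$ with $g\in C_0^\I(\R)$. By \eqref{nec}, the left-hand side equals $\int F_\chi(\om,c)g(c)\,dc$. Hence, for almost every $(\om,c)$,
\EQ{\label{F}
 F_\chi(\om,c)={}&\int(\ell_\om-c)_+\Theta^{\al\be}\p_\al\p_\be\chi\,dz\\
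 &-\int\bigl[\chi1_{\ell_\om>c}-(\ell_\om-c)_+\chi_t\bigr]d\mu.}
By \eqref{F1} and density, the exceptional set can be taken independent of $\chi$. The point of \eqref{F} is that its first term is Lipschitz continuous in $(\om,c)$.

For each $\om$ we also have
\EQ{\label{ftc}
 u(0,y)=u(s,y+s\om)-\int_0^s(L_\om u)(s',y+s'\om)\,ds'}
for almost every $(s,y)$. We call $x\in\R^d$ {\em regular} if, for almost every $\om$, the hyperplane through $(0,x)$ (that is, $c=-x\cdot\om$) has the following properties: \eqref{F1} holds, \eqref{F} holds for all $\chi$, and \eqref{ftc} holds for almost every $(s,y)\in\R\times(x+\om^\perp)$. By Fubini's theorem, almost every $x$ is regular.

\subsection{The flux created by a bubble}
Let $0<\e<1$ be a constant to be fixed later. A dyadic cube $Q\subset\R^d$ with center $x_Q$ is called a {\em bubble} if
\[
 \frac1{|Q|}\int_Q|u(0)|>\e(\diam Q)^{1-d/2}.
\]
Let $D(Q,x):=|x_Q-x|+\diam Q$. We say that $Q$ is {\em seen from $x$ at the scale $k\in\mathbb Z$} if $2^k\le D(Q,x)<2^{k+1}$.

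\begin{lem}\label{lem:bubble}
There are $\eta>0$ and $\chi\in C_0^\I(\R^{1+d}\setminus\{0\})$ with $0\le\chi\le1$, depending only on $K$ and $\e$, with the following property. Let $x$ be regular, and put $\chi_k(z):=\chi(2^{-k}(z-(0,x)))$. If some bubble is seen from $x$ at the scale $k$, then
\[
 F_{\chi_k}(\om,-x\cdot\om)\ge\eta
\]
for a set of $\om$ of positive measure.
\end{lem}
\begin{proof}
We may assume that $x=0$. Let $Q$ be the bubble, $\la:=\diam Q$, $B:=B(x_Q,\la)$ and $D:=|x_Q|+\la$. By \eqref{morrey}, we can fix $\de=\de(K,\e)\in(0,1)$ such that
\[
 \int_{B'}|u(0)|\gec\e\la^{1+d/2},\qquad B':=B\setminus B(0,\de\la).
\]
Note that $\de D/3\le|y|\le D$ for $y\in B'$.

Let $S_y:=S^{d-1}\cap y^\perp$, equipped with its $(d-2)$-dimensional measure. By the coarea formula,
\EQ{\label{coarea}
 \int_{\R^d}\int_{S_y}g(y,\om)\,d\om\,dy=\int_{S^{d-1}}\int_{\om^\perp}g(y,\om)|y|\,dy\,d\om}
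for $g\ge0$. Let $M\ge1$. We integrate \eqref{ftc} over $y\in B'$ and $\om\in S_y$, and average over $s\in[M\la,2M\la]$. This gives $\e\la^{1+d/2}\lec I_1+I_2$, where
\begin{align*}
 I_1&:=\frac1{M\la}\int_{M\la}^{2M\la}\!\!\int_B\int_{S_y}|u(s,y+s\om)|\,d\om\,dy\,ds,\\
 I_2&:=\int_0^{2M\la}\!\!\int_{B'}\int_{S_y}|L_\om u(s,y+s\om)|\,d\om\,dy\,ds.
\end{align*}

The term $I_1$ is small because the rays spread out. To see this, fix $s>0$, apply \eqref{coarea}, and change variables to $\xi=y+s\om$. The gradient of $\om\mapsto\xi\cdot\om$ on the sphere has length $|\xi-s\om|=|y|$ where $\xi\cdot\om=s$. So a second application of the coarea formula shows that, for $\varphi\ge0$,
\[
 \int_B\int_{S_y}\varphi(y+s\om)\,d\om\,dy=\int_{\R^d}\varphi(\xi)J_s(\xi)\,d\xi,
\]
where $J_s(\xi)$ is the $(d-2)$-dimensional measure of
\[
 \{\om\in S^{d-1}\mid\xi\cdot\om=s,\ \xi-s\om\in B\}.
\]
This set is the part of a $(d-2)$-dimensional sphere inside a ball of radius $\la/s$. Therefore $J_s\lec(\la/s)^{d-2}$. All the points in $I_1$ belong to $\BB((0,x_Q),4M\la)$, so H\"older's inequality and \eqref{morrey} give
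\[
 I_1\lec\la^d\Bigl(\frac{M^{2-d}}{M\la^{d+1}}\,K_1M\la\Bigr)^{1/2^*}=(K_1M^{2-d})^{1/2^*}\la^{1+d/2}.
\]
Since $d\ge3$, we can fix $M=M(K,\e)$ so large that $\e\la^{1+d/2}\lec I_2$.

The points $z=(s,y+s\om)$ in $I_2$ satisfy $|z|^2=2s^2+|y|^2$, and hence $\de/3\le2^{-k}|z|\le8M$. Choose $\chi$ equal to $1$ on $\de/3\le|z|\le8M$. The hyperplane $\om^\perp$ meets $B$ only if $|x_Q\cdot\om|\le\la$, and the set of such $\om$ has measure $O(\la/D)$. By Cauchy-Schwarz and \eqref{coarea},
\[
 I_2^2\lec M\la^{d+1}D\int_{|x_Q\cdot\om|\le\la}F_{\chi_k}(\om,0)\,d\om\lec M\la^{d+2}\|F_{\chi_k}(\cdot,0)\|_{L^\I}.
\]
This proves the lemma, with $\eta$ a small multiple of $\e^2/M$.
\end{proof}

If $\diam Q\ll D(Q,x)$, then only few hyperplanes through $(0,x)$ pass near the bubble. Formula \eqref{F} spreads the lower bound over a set of directions of fixed size.

\begin{lem}\label{lem:scales}
There is $n_*=n_*(K,\e)$ such that from any regular point, bubbles are seen at no more than $n_*$ scales.
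\end{lem}
\begin{proof}
Assume that the point is $0$. The constants in this proof may depend on $K$ and $\e$. Put
\[
 F_k(\om):=F_{\chi_k}(\om,0),\qquad \Lambda_k(\om):=\int(\ell_\om)_+\Theta^{\al\be}\p_\al\p_\be\chi_k\,dz.
\]
We have $|z|\lec2^k$ on $\supp\chi_k$, and $|\p^j\chi_k|\lec2^{-jk}$. Hence \eqref{morrey} and \eqref{F} imply
\[
 |\Lambda_k(\om)-\Lambda_k(\om')|\le C_1|\om-\om'|,\qquad \|F_k-\Lambda_k\|_{L^\I}\le C_1|\mu|(\supp\chi_k),
\]
with $C_1$ independent of $k$. The supports of the $\chi_k$ have bounded overlap. So $C_1|\mu|(\supp\chi_k)\le\eta/4$ for all but a bounded number of $k$, and by \eqref{F1},
\EQ{\label{sumF}
 \sum_{k\in\mathbb Z}\int_{S^{d-1}}F_k\,d\om\lec1.}

Suppose that $k$ is not exceptional, and that a bubble is seen at the scale $k$. By Lemma~\ref{lem:bubble}, $\Lambda_k\ge3\eta/4$ at some point. Then $\Lambda_k\ge\eta/2$ on the spherical cap of radius $\eta/(4C_1)$ about that point, and $F_k\ge\eta/4$ almost everywhere on this cap. Since all the $F_k$ are nonnegative, \eqref{sumF} bounds the number of such $k$.
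\end{proof}

\subsection{Counting the bubbles}

\begin{lem}\label{lem:count}
The number of bubbles is at most $C^{n_*}$, where $C=C(d)$.
\end{lem}
\begin{proof}
Let $\mathcal E$ be a finite family of bubbles, and put
\[
 P(x,r):=\{Q\in\mathcal E\mid D(Q,x)<r\}.
\]
Choose $x_0$ and $r_0$ with $P(x_0,r_0)=\mathcal E$, and let $r_j:=4^{-j}r_0$. Inductively, let $x_{j+1}$ maximize $\#P(x,r_{j+1})$ over $|x-x_j|\le r_j$. Set $n_j:=\#P(x_j,r_j)$.

Only $O(1)$ cubes in $P(x_j,r_j)$ have diameter $\ge r_j/8$. The centers of the others are covered by $O(1)$ balls of radius $r_j/8$ centered in $B(x_j,r_j)$. Hence
\EQ{\label{doubling}
 n_j+1\le C_2(n_{j+1}+1),\qquad C_2=C_2(d).}
Fix $J$ so large that $n_J=0$, and a regular point $x$ with $|x-x_J|\le r_J$. Then $|x-x_j|\le2r_j$ for all $j\le J$.

Suppose that $n_{j+1}<n_j$. We claim that some $Q\in P(x_j,r_j)$ satisfies
\EQ{\label{drop}
 r_j/8\le D(Q,x)<3r_j.}
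The upper bound holds for all of them. If the lower bound failed for all of them, then for any $Q_0\in P(x_j,r_j)$ we would have $P(x_j,r_j)\subset P(x_{Q_0},r_{j+1})$. This would give $n_{j+1}\ge n_j$, so the claim is true.

Each scale is compatible with \eqref{drop} for at most three values of $j$. By Lemma~\ref{lem:scales}, there are thus at most $3n_*$ indices $j<J$ with $n_{j+1}<n_j$. Using \eqref{doubling} at these indices, we obtain $\#\mathcal E=n_0\le C_2^{3n_*}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onepass} for $p=p_S$]
We use a variant of the refined Sobolev inequality of \cite{GMO}. Let $f:=u(0)$, and let $f_Q$ be its mean on $Q$. For almost every $x$,
\[
 f(x)=\sum_{Q\ni x}(f_{Q'}-f_Q),
\]
where $Q$ runs over the dyadic cubes containing $x$, and $Q'$ is the child of $Q$ containing $x$. Write $f=f_1+f_2$, where $f_1$ is the sum over the bubbles.

By \eqref{morrey}, the term belonging to a cube $Q$ of diameter $\la$ is $O(K_1\la^{1-d/2})1_Q$, so its $L^{2^*}$ norm is $O(K_1)$. By Lemma~\ref{lem:count}, it follows that $\|f_1\|_{2^*}\le C(K,\e)$.

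If $Q$ is not a bubble, then by definition and by Poincar\'e's inequality,
\[
 |f_{Q'}-f_Q|\lec\min\bigl(\e\la^{1-d/2},\la\MM(\na f)(x)\bigr).
\]
Summing over $\la$ gives $|f_2|^{2^*}\lec\e^{4/(d-2)}\MM(\na f)^2$. The maximal theorem and the conservation of energy now yield
\[
 \tfrac12\|\vec u(0)\|_\HH^2=E+\tfrac1{2^*}\|f\|_{2^*}^{2^*}\le K+C(K,\e)+C_3\e^{4/(d-2)}\|\na f\|_2^2,
\]
where $C_3$ depends only on $d$. Choosing $\e$ with $C_3\e^{4/(d-2)}\le1/4$, we obtain \eqref{goal}.
\end{proof}

\section{Global dynamics}

In order to apply Theorem~\ref{thm:onepass} to a global solution, we need to know that it keeps returning to a fixed ball. This is due to Cazenave~\cite{Caz} for (KG), and to Duyckaerts, Kenig and Merle~\cite{DKM1} for (W). We reproduce their argument in order to cover all the cases at once.

\begin{lem}\label{lem:liminf}
Assume {\rm(KG)} or {\rm(W)}. If $T_+=\I$, then
\[
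 \liminf_{t\to\I}\|\vec u(t)\|_\HH^2\le\frac{2(p+1)}{p-1}E(\vec u).
\]
\end{lem}
\begin{proof}
Let $y(t):=\int\varphi(x/t)u^2\,dx$. For (KG) we take $\varphi=1$. For (W) we take $\varphi\in C_0^\I(\R^d)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B(0,2)$. In this case, (A) and (C) show that on $|x|>R+t$ the solution agrees with a global solution which is arbitrarily small if $R$ is large. By the inequalities of Sobolev and Hardy,
\[
 \int_{|x|\ge2t}\bigl[|\p u|^2+|u|^{2^*}+|x|^{-2}u^2\bigr]dx\to0\qquad(t\to\I).
\]
Hence in both cases
\begin{align*}
 y'&=2\int\varphi(x/t)uu_t\,dx+o(t),\\
 y''&=4\|u_t\|_2^2+(p-1)\|\vec u\|_\HH^2-2(p+1)E+o(1).
\end{align*}
If the lemma fails, then $y''\ge(4+2\kappa)\|u_t\|_2^2+2\kappa$ for some $\kappa>0$ and all large $t$. In particular $y'\ge\kappa t$ for large $t$, and so $(y')^2\le(4+\kappa)y\|u_t\|_2^2$. Thus $yy''\ge(1+b)(y')^2$ for some $b>0$. Then $y^{-b}$ is positive, concave and strictly decreasing on a half-line $(t_*,\I)$, which is impossible.
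\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
If $T_+=\I$, then Lemma~\ref{lem:liminf} gives a number $R$, depending only on $\|\vec u(0)\|_\HH$, such that $\|\vec u(t)\|_\HH\le R$ at $t=0$ and along a sequence $t\to\I$. By Theorem~\ref{thm:onepass}, $\|\vec u(t)\|_\HH\le R_*$ for all $t\ge0$. This proves (1).

If $T_+<\I$ and the norm does not tend to infinity, then it is bounded along a sequence $t\to T_+$. By Theorem~\ref{thm:onepass} it is then bounded on $[0,T_+)$. If it does tend to infinity, then by continuous dependence all nearby solutions violate the bound in (1), which is uniform on bounded sets of data. So they are not global.
\end{proof}

\section{The blow-up rate}

In this section $p<p_S$. By Lemma~\ref{lem:local}, it suffices to bound space-time averages. The identity \eqref{q} shows that the energy density is positive up to a term of lower order. Moreover, the energy current obeys
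\EQ{\label{speed}
 |u_t\na u|\le(1-4\theta^2)^{-1/2}q.}
In this sense the energy travels with bounded speed, although the bound is larger than $1$. We exploit this with a test function in the manner of \cite{MP}, supported in a cone wider than the light cone.

\begin{prop}\label{prop:cone}
Let $\de_p^{-1}<c_1<c_2<\de^{-1}$ and $R>0$. Suppose that $u\in H^1_{\rm loc}\cap L^{p+1}_{\rm loc}$ satisfies \eqref{eq} and \eqref{cons} in the sense of distributions on $\{\de|x|<-t<R\}$. Put
\[
 \Gamma_\tau:=\{\tau/2\le-t\le2\tau,\ |x|\le c_1|t|\}.
\]
Then for $0<\tau<R/8$,
\[
 \tau^{\si-1}\int_{\Gamma_\tau}\bigl[|\p u|^2+|u|^{p+1}\bigr]dz\le C+C_RA_1\tau^\si.
\]
Here $A_1$ is the integral of $|\p u|^2+u^2+|u|^{p+1}$ over the set $\{R/2\le-t\le3R/4,\ |x|\le c_2|t|\}$. The constant $C$ depends only on $d,p,c_1,c_2$, and $C_R$ depends also on $R$.
\end{prop}
\begin{proof}
In this proof the constants may depend on $c_1$ and $c_2$. Since $c_1\de_p>1$, we can fix $\theta\in(\frac1{p+1},\frac12)$ such that
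\[
 \kappa:=1-c_1^{-1}(1-4\theta^2)^{-1/2}>0.
\]
Fix an integer $k\ge4$ with $1-2/k\ge2/(p+1)$. Let $f$ decrease from $1$ to $0$, and let $g$ increase from $0$ to $1$, with
\[
 -f'(r)=\text{const}\cdot\bigl((r-c_1)(c_2-r)\bigr)_+^k,\qquad g'(r)=\text{const}\cdot\bigl((r-\tfrac14)(4-r)\bigr)_+^k.
\]
Writing $s:=-t$, we put
\[
 \varphi:=f(|x|/s)g(s/\tau),\qquad w:=-\varphi_t.
\]
Then
\[
 sw=\tilde f(|x|/s)g(s/\tau)+f(|x|/s)\tilde g(s/\tau),
\]
where $\tilde f(r):=-rf'(r)$ and $\tilde g(r):=rg'(r)$ are nonnegative. Since $|x|\ge c_1s$ on the support of $\na\varphi$, we have
\EQ{\label{w1}
 |\na\varphi|\le w/c_1,\qquad w\gec1/\tau\quad\text{on }\Gamma_\tau.}
Each $\psi\in\{f,g,\tilde f,\tilde g\}$ is bounded, and behaves like a power of order at least $k$ at the finite ends of its support. So $|\psi^{(j)}|\lec\psi^{1-2/k}$ for $j\le2$, and therefore $|\Box w|\lec s^{-3}(sw)^{2/(p+1)}$. By Young's inequality and \eqref{q},
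\EQ{\label{w2}
 |\Box w|u^2\le\tfrac\kappa2wq+Cs^{-3-2a}1_{\{s\ge\tau/4,\ |x|\le c_2s\}}.}
The integral of the last term is $O(\tau^{-\si})$, because $d-3-2a=-\si-1$ and $\si>0$.

Let $\zeta(s)\in[0,1]$ be smooth, with $\zeta=1$ for $s\le R/2$ and $\zeta=0$ for $s\ge3R/4$. On the support of $\zeta'$, the functions $\varphi$ and $w$ do not depend on $\tau$. Test the conservation law for the energy with $\zeta\varphi$, and \eqref{q} with $\zeta w$. The result is
\[
 \int\zeta wq\,dz=-\int\zeta u_t\na u\cdot\na\varphi\,dz+\frac\theta2\int\zeta u^2\Box w\,dz+O(C_RA_1).
\]
By \eqref{speed} and \eqref{w1}, the first term on the right is at most $(1-\kappa)\int\zeta wq\,dz$. Using \eqref{w2} for the second term, we arrive at
\[
 \frac\kappa2\int\zeta wq\,dz\le C\tau^{-\si}+C_RA_1.
\]
The lower bound in \eqref{w1} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Translate $z_0$ to the origin. Suppose that $u$ is a solution in a cone $\{\de|x|<-t<R\}$ with $0<\de<\de_p$. By Proposition~\ref{prop:cone}, the rescaled solution $v:=\tau^au(\tau\,\cdot)$ satisfies
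\EQ{\label{v}
 \int_{\Gamma_1}\bigl[|\p v|^2+v^2+|v|^{p+1}\bigr]dz\le C+C_RA_1\tau^\si,}
where we used $v^2\le1+|v|^{p+1}$. Since $c_1>1$, the disc $\{t=-1,\ |x|\le1\}$ lies in the interior of $\Gamma_1$. Covering it by small balls and applying Lemma~\ref{lem:local}, we conclude that
\[
 W(z_0,\tau)=\int_{|x|<1}\bigl[|\p v|^2+v^2\bigr](-1,x)\,dx\le C(d,p,\de)
\]
as soon as $\tau<\min(1,R/8)$ and $C_RA_1\tau^\si\le1$. This proves (2) under the first of its conditions.

It also proves the upper bound in (1). Indeed, for $z_0=(T_+,x_0)$ we may take $\de=\de_p/2$ and $R=T_+$, and then $A_1$ is bounded uniformly in $x_0$. The lower bound is standard. If $\sup_{x_0}W((T_+,x_0),\tau)$ is small enough for some $\tau\le1$, then the rescaled data at the time $T_+-\tau$ are uniformly small on all balls of radius $4$. By (B) and (C), the solution then extends in the uniformly local space up to the time $T_+ +\tau$, which is a contradiction.

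Finally, let $T$ be differentiable at $x_0$ with $|\na T(x_0)|<1$. Take Lorentz coordinates $(t',x')$ centered at $(T(x_0),x_0)$, in which the tangent plane to the graph of $T$ is $\{t'=0\}$. For small $R$, the cone $\{\frac12\de_p|x'|<-t'<R\}$ lies in the domain of $u$. The equations \eqref{eq} and \eqref{cons}, as well as the space-time class $H^1_{\rm loc}\cap L^{p+1}_{\rm loc}$, are Lorentz invariant. So Proposition~\ref{prop:cone} applies in the new coordinates.

The open cone $\{|x'|<-c_1t'\}$ contains the closed backward light cone without its vertex. Hence, in the original coordinates centered at the same point, it contains $\{t<0,\ |x|\le c_0|t|\}$ for some $c_0>1$, and on this set $|t|\simeq|t'|$. Summing the estimate of the proposition over a bounded number of scales comparable to $\tau$, we obtain \eqref{v} for small $\tau$, with $c_0$ in place of $c_1$ and with constants depending on $\na T(x_0)$. Then Lemma~\ref{lem:local} bounds $W$ as before.

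By Rademacher's theorem, $T$ is differentiable almost everywhere. At a non-characteristic point of differentiability, \eqref{nonchar} implies $|\na T|\le\de<1$. This proves the last assertion.
\end{proof}

\end{document}
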